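\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{epigraph,mathrsfs,enumitem}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}
\newtheorem{step}{Step}

\def\defin#1{\textbf{#1}}
\newcommand{\YY}{\mathbb Y}
\newcommand{\FF}{\mathbf F}
\newcommand{\RR}{\mathscr R}
\newcommand{\Srel}{\mathscr S}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\TT}{\mathcal T}
\newcommand{\inv}{^{-1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\acts}{\curvearrowright}
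\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\diam}{diam}

\title{On dense acylindrically hyperbolic subgroups in full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a countable acylindrically hyperbolic group embeds densely in the full group of some ergodic probability measure preserving equivalence relation if and only if it has no non-trivial finite normal subgroup. This applies to all torsion-free non-elementary hyperbolic groups, and so provides dense subgroups with Kazhdan's property (T). The associated invariant random subgroups (IRS's) are co-highly transitive, which makes the result a measured version of the high transitivity theorem of Hull and Osin. The main tool is a Dehn filling theorem for IRS's: every IRS of a hyperbolically embedded subgroup which avoids a certain finite set is the trace of an IRS of the ambient group.
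\end{abstract}

\noindent\textbf{keywords:} Full groups, dense subgroups, IRS, acylindrically hyperbolic groups, Dehn filling, high transitivity, property (T).

\tableofcontents

\section{Introduction}
\epigraph{\it Mire vuestra merced [\dots] que aquellos que all\'i se parecen no son gigantes, sino molinos de viento.}{--- Cervantes, \emph{Don Quijote}, I.8}

Let $\Gamma$ be a countable group with a probability measure preserving (\defin{p.m.p.}) action on a standard atomless space $(\Omega,\mu)$, and let $\RR$ be its orbit equivalence relation. The \defin{full group} $[\RR]$ consists of the p.m.p.\ transformations which send almost every point into its own orbit. It is a Polish group for the metric $d_u(S,T)\coloneqq\mu(\{\omega\colon S\omega\neq T\omega\})$. We call the action \defin{dense} when it is ergodic and the image of $\Gamma$ is dense in $[\RR]$. The stabilizer of a $\mu$-random point is an invariant random subgroup (\defin{IRS}): its law is a conjugation-invariant probability measure on the compact space $\Sub(\Gamma)$ of subgroups.

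Dense actions are very far from being free. Eisenmann and Glasner \cite{EG} showed that they are \defin{highly transitive}, that is $k$-transitive for every $k$, on almost every orbit. A faithful dense action is thus a measured counterpart of a dense embedding into $\Sym(\mathbb N)$.

For the free group $\FF_r$, $r\geq 2$, these actions are well understood. Le Ma\^itre \cite{LM14} proved that every ergodic p.m.p.\ equivalence relation of cost $<r$ comes from a dense action of $\FF_r$. Carderi, Gaboriau and Le Ma\^itre \cite{CGL} then showed that the action can be taken \defin{totipotent}, which means that the support of its IRS is the set of all infinite index subgroups.

In $\Sym(\mathbb N)$, the corresponding theory goes far beyond free groups. Recall that a group is \defin{acylindrically hyperbolic} when it admits a non-elementary acylindrical action on a Gromov hyperbolic space \cite{Osi16}. Hull and Osin \cite{HO} proved that every countable such group without non-trivial finite normal subgroups has a faithful highly transitive action. The purpose of this paper is to establish the measured statement in the same generality.

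\begin{theoremA}
Let $\Gamma$ be a countable acylindrically hyperbolic group without non-trivial finite normal subgroups. Then there are an ergodic p.m.p.\ equivalence relation $\RR$ and an injective homomorphism $\Gamma\to[\RR]$ with dense image.

Moreover, given $r\geq2$ and an ergodic p.m.p.\ equivalence relation $\Srel$ of cost $<r$, one can arrange that the action of some subgroup $F\simeq\FF_r$ of $\Gamma$ factors, with the same stabilizers, onto a dense totipotent action with orbit relation $\Srel$.
\end{theoremA}

The hypothesis on finite normal subgroups is necessary, since such a subgroup would be normal in $[\RR]$, which is an infinite simple group \cite{Eig}. The theorem covers torsion-free non-elementary hyperbolic groups, mapping class groups of closed orientable surfaces of genus at least $3$ and $\mathrm{Out}(\FF_n)$ for $n\geq3$; see \cite{HO} for more examples. Applying it to a torsion-free cocompact lattice of $\mathrm{Sp}(n,1)$, $n\geq 2$, we see that \emph{a group with property \textup{(T)} can be dense in a full group}. We know of no earlier example.

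It also follows that \emph{every group as in Theorem A has an ergodic IRS $L$ such that $\Gamma\acts\Gamma/L$ is almost surely faithful and highly transitive}, which contains the theorem of Hull and Osin. The subgroup $L$ that we construct is a free group. There are uncountably many non-isomorphic choices for $\RR$ (Remark~\ref{rem: many}). Finally, $\Gamma$ is dense in $\Aut(\Omega,\mu)$ for the weak topology, because ergodic full groups are \cite[Prop.~3.1]{Kec}.

Let us now describe the context. Bowen, Grigorchuk and Kravchenko \cite{BGK} constructed many IRS's of acylindrically hyperbolic groups, and Glasner and Hase \cite{GH} obtained faithful ones; see also \cite{Win} for groups that surject onto $\mathbb Z$. These constructions take place inside a proper normal subgroup. The stabilizers of a dense action, on the contrary, are maximal and not normal, so they lie in no proper normal subgroup. The method of \cite{LM14,CGL} is to modify generators on small sets, and this destroys the relations of a non-free group. The inductive construction of \cite{HO} yields a single subgroup and no invariant measure. Nor can one start from finite quotients: $\Gamma$ may have none, and a hyperbolic group which is not residually finite has recently been announced \cite{OAI}.

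Our substitute is a random version of group theoretic Dehn filling \cite{Osi07,GM,DGO}, in which the subgroup that is filled in need not be normal.

\begin{theoremB}
Let $F$ be a hyperbolically embedded subgroup of a countable group $\Gamma$. There is a finite set $\Phi\subseteq F\setminus\{1\}$ with the following property. For every IRS $H$ of $F$ which is almost surely disjoint from $\Phi$, there is an IRS $L$ of $\Gamma$ such that $L\cap F$ has the same law as $H$. Moreover $L$ is almost surely a free product of subgroups of conjugates of $F$.
\end{theoremB}

The main idea is to visit the cosets of $F$ one after the other and to attach an independent copy of $H$ to each of them, unless the subgroups already chosen identify this coset with an earlier one. We show that the law of the outcome does not depend on the order of the visit. In particular it does not depend on the starting point, so it is invariant. For Theorem~A, we fill a free subgroup with the IRS of \cite{CGL}, and a generating family of cyclic subgroups with random coprime exponents. A commutator argument (Section~\ref{sec: density}) then spreads density from the free subgroup to $\Gamma$.

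The geometry relies on the strong projection axioms of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}. Windmills were introduced by Dahmani, Guirardel and Osin \cite{DGO}, and were adapted to projection complexes in \cite{CMM,BDD}; these works deal with families of subgroups that are invariant under the whole group. Making a free choice at each new cone point is reminiscent of the construction of polygonal complexes by Ballmann and Brin \cite{BB}. Cutting $3$-cycles by commutators is a standard technique for topological full groups \cite{Mat,Nek}.

Our stabilizers never contain short elements, so we obtain totipotency only for the restriction to $F$. This leaves the following open.

\begin{question*}
Does every torsion-free non-elementary hyperbolic group admit a dense action whose IRS has all the quasiconvex subgroups of infinite index in its support?
\end{question*}

\section{Projection systems and convex sets}

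\begin{definition}[{\cite[Sect.~2]{BBFS}}]
A \defin{projection system} with constant $\theta>0$ is a countable set $\YY$ of \defin{vertices}, together with symmetric functions $d_Y\colon(\YY\setminus\{Y\})^2\to[0,\infty]$ which satisfy the triangle inequality and the following axioms.
\begin{enumerate}[label=(A\arabic*)]
\item $d_Y(X,X)\leq\theta$.
\item If $d_Y(X,Z)>\theta$, then $d_Z(X,\cdot)=d_Z(Y,\cdot)$.
\item For all $X,Z$, only finitely many $Y$ satisfy $d_Y(X,Z)>\theta$.
\end{enumerate}
\end{definition}

Group actions on $\YY$ are required to satisfy $d_{\gamma Y}(\gamma X,\gamma Z)=d_Y(X,Z)$, and $\Gamma_Y$ denotes the stabilizer of $Y$. A subgroup $H\leq\Gamma_Y$ is \defin{deep} (at $Y$) when $d_Y(X,hX)>12\theta$ for all $h\in H\setminus\{1\}$ and $X\neq Y$. We say that \defin{stabilizers act properly} when the $d_Y$ take finite values and $\{g\in\Gamma_Y\colon d_Y(X,gX')\leq R\}$ is finite for all $X,X'\neq Y$ and $R>0$. In that case, by (A1), an element fixing two vertices has finite order.

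\begin{theorem}[{\cite[Thm.~4.1]{BBFS}}]\label{thm: BBFS}
Let $\YY$ be a countable collection of metric spaces, with non-empty subsets $p_Y(X)\subseteq Y$ for $X\neq Y$. Put $d^p_Y(X,Z)\coloneqq\diam(p_Y(X)\cup p_Y(Z))$. Suppose that $d^p$ satisfies \textup{(A1)} and \textup{(A3)} with a constant $\theta_0$, and that $d^p_Y(X,Z)>\theta_0$ implies $d^p_Z(X,Y)\leq\theta_0$. Then $\YY$ carries a projection system $d$ with constant $11\theta_0$ such that $|d-d^p|\leq2\theta_0$. It is invariant under every group which preserves the metrics and the projections.
\end{theorem}

\subsection{Intervals and chains}

The \defin{interval} between two vertices is the finite set
\[[X,Z]\coloneqq\{Y\notin\{X,Z\}\colon d_Y(X,Z)>2\theta\}.\]
Note that $[X,X]=\emptyset$. A set $S\subseteq\YY$ is \defin{convex} if $[X,Z]\subseteq S$ for all $X,Z\in S$.

\begin{lemma}\label{lem: intervals}
Let $Y\in[X,Z]$. Then:
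\begin{enumerate}[label=(\alph*)]
\item $[Y,U]\subseteq[X,U]\cup[Z,U]$ for every vertex $U$;
\item $[X,Z]=[X,Y]\cup\{Y\}\cup[Y,Z]$;
\item if $V\in[Y,Z]$, then $Y\in[X,V]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V\neq Y$. One of $d_Y(X,V)$ and $d_Y(Z,V)$ exceeds $\theta$, so $d_V(Y,\cdot)$ equals $d_V(X,\cdot)$ or $d_V(Z,\cdot)$. This gives (a) and the inclusion $\subseteq$ in (b). If $V\in[Y,Z]$, then $d_Y(Z,\cdot)=d_Y(V,\cdot)$, whence (c). In turn $d_V(X,\cdot)=d_V(Y,\cdot)$, so $V\in[X,Z]$. The case $V\in[X,Y]$ is symmetric.
\end{proof}

Given a convex set $S$ and a vertex $U$, say that $X\in S$ is \defin{visible} from $U$ if $[X,U]\cap S=\emptyset$. By (b) and induction, if $X\in S$ is not visible from $U$, then $[X,U]$ contains a vertex of $S$ which is.

A \defin{chain} is a sequence $Y_0,\dots,Y_k$ whose consecutive terms are distinct and whose \defin{angles} $d_{Y_i}(Y_{i-1},Y_{i+1})$, $0<i<k$, exceed $2\theta$. The next lemma is essentially in \cite[Sect.~2]{BBFS}.

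\begin{lemma}\label{lem: chain}
The terms of a chain are pairwise distinct. The function $d_{Y_i}(Y_j,\cdot)$ equals $d_{Y_i}(Y_{i-1},\cdot)$ for $j<i$, and $d_{Y_i}(Y_{i+1},\cdot)$ for $j>i$. Moreover $[Y_0,Y_k]=\{Y_1,\dots,Y_{k-1}\}\cup\bigcup_i[Y_i,Y_{i+1}]$.
\end{lemma}
\begin{proof}
For $j<i-1$, induction on $i-j$ gives $d_{Y_{i-1}}(Y_j,Y_i)=d_{Y_{i-1}}(Y_{i-2},Y_i)>\theta$, and we apply (A1) and (A2). The case $j>i$ is symmetric. The last assertion follows from Lemma~\ref{lem: intervals}(b).
\end{proof}

\begin{lemma}\label{lem: tree}
Let $\TT$ be a tree with at least one edge, whose nodes are alternately black and white. Attach to each black node $v$ a convex set $T_v$, and to each white node $u$ a vertex $y_u$ which belongs to $T_v$ for every neighbour $v$ of $u$. Assume that:
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item the neighbours of a black node carry distinct vertices;
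\item if $v\neq v'$ are neighbours of $u$, then $d_{y_u}(X,X')>10\theta$ for all $X\in T_v\setminus\{y_u\}$ and $X'\in T_{v'}\setminus\{y_u\}$.
\end{enumerate}
Then the following hold.
\begin{enumerate}[label=(\alph*)]
\item Let $v_0,u_1,\dots,u_k,v_k$ be a geodesic with $k\geq1$, let $X\in T_{v_0}$ and $X'\in T_{v_k}$. The sequence $X,y_{u_1},\dots,y_{u_k},X'$ is a chain with angles $>10\theta$, once $X$ is deleted if it equals $y_{u_1}$ and $X'$ is deleted if it equals $y_{u_k}$.
\item The union of the $T_v$ is convex.
\item The $y_u$ are pairwise distinct, and $y_u\in T_v$ only if $v$ is adjacent to $u$. Every other vertex of the union belongs to exactly one $T_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (a) is immediate. Two consecutive terms of this chain lie in a common $T_v$, so (b) follows from Lemma~\ref{lem: chain}. A chain with at least two terms has distinct ends. Hence if $X\in T_v\cap T_{v'}$ with $v\neq v'$, then $X=y_u$ for a common neighbour $u$ of $v$ and $v'$. Together with (T1), this gives (c).
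\end{proof}

\subsection{A projection system with generating stabilizers}

\begin{proposition}\label{prop: geometry}
Let $\Gamma$ be as in Theorem A and let $r\geq2$. Then $\Gamma$ acts on a projection system $\YY$ whose stabilizers act properly, and there are representatives $Z,Y_1,Y_2,\dots$ of the orbits such that:
\begin{enumerate}[label=(\roman*)]
\item $\Gamma_Z$ is isomorphic to $\FF_r$ and is deep at $Z$;
\item there are elements $g_i\in\Gamma_{Y_i}$ of infinite order which generate $\Gamma$, and an integer $n_0\geq1$ such that $\la g_i^n\ra$ is a deep normal subgroup of $\Gamma_{Y_i}$ for all $i$ and all $n\geq n_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{An auxiliary system.} By \cite[Thm.~2.24]{DGO}, $\Gamma$ has an infinite cyclic hyperbolically embedded subgroup $\la a\ra$. By \cite[Thm.~1.4]{Osi16}, $a$ is loxodromic and WPD for an action on a hyperbolic space. Since $\la a\ra$ is almost malnormal \cite[Prop.~2.8]{DGO}, it is the maximal virtually cyclic subgroup containing $a$. By \cite[Thm.~H]{BBF}, the translates of an orbit of $\la a\ra$, with nearest point projections, satisfy the hypotheses of Theorem~\ref{thm: BBFS}. So $\YY_0\coloneqq\Gamma/\la a\ra$ is a projection system whose stabilizers act properly. Let $\theta$ be its constant and let $O\coloneqq\la a\ra$ be its base vertex. No non-trivial element fixes two vertices of $\YY_0$. In this proof, all intervals are taken in $\YY_0$.

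The set $\mathcal X\coloneqq\{x\in\Gamma\setminus\la a\ra\colon[O,xO]=\emptyset\}$ is symmetric, and is invariant under left and right multiplication by $a$. By Lemma~\ref{lem: intervals}(b), any two vertices are joined by a finite sequence whose consecutive intervals are empty. So $\mathcal X$ and $a$ generate $\Gamma$.

\smallskip
\emph{A labelled graph.} Let $n_0\coloneqq3000$. Let $\Theta$ be the disjoint union of a wedge $\Theta_0$ of $r$ cycles of length $n_0$, and of graphs $\Theta_1,\Theta_2,\dots$ with one vertex and one edge each. We label each oriented edge $e$ by some $x_e\in\mathcal X$, with $x_{\bar e}=x_e\inv$. The angle between two distinct oriented edges $e,e'$ with the same origin is $d_O(x_eO,x_{e'}O)$. We require that:
\begin{itemize}
\item all the angles exceed $6\theta$;
\item angles at different vertices of $\Theta$ are different;
\item the labels $g_i$ of the loops $\Theta_i$, $i\geq1$, generate $\Gamma$.
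\end{itemize}
On $\Theta_0$, start from any labelling and replace $x_e$ by $a^{k_e}x_ea^{-k_{\bar e}}$. The angles at a vertex depend only on the integers $k_e$ of the edges issuing from it. By properness they become as large as we wish when these integers are far apart. Next, the angle of a loop labelled $a^kx$ is $d_O(a^kxO,x\inv O)$, which tends to infinity with $k$. We use one such loop for each $x\in\mathcal X$, and for one of these elements two more loops $a^{k'}x$ and $a^{k''}x$, with $k'-k$ and $k''-k$ coprime. The exponents are chosen in turn so that the angles increase. These labels generate $a$, hence $\Gamma$.

\smallskip
\emph{Trees.} Fix a base vertex in $\Theta_i$. Map the universal cover of $\Theta_i$ to $\YY_0$ by sending the end of the path $e_1\cdots e_k$ to $x_{e_1}\cdots x_{e_k}O$. Non-backtracking paths are sent to chains with angles $>6\theta$ and empty consecutive intervals. By Lemma~\ref{lem: chain} the map is injective, its image $T_i$ is convex, and for $X,X'\in T_i$ the interval $[X,X']$ is the set of interior vertices of the segment of the tree from $X$ to $X'$. In particular the tree structure is determined by the set $T_i$. The group $\pi_1(\Theta_i)$ embeds in $\Gamma$. Its image is a group $F\simeq\FF_r$ for $i=0$, and is $\la g_i\ra$ for $i\geq1$. Let $\YY$ be the set of all the translates $\gamma T_i$, $i\geq0$, each endowed with its tree metric.

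Suppose that $T_i$ and $\gamma T_j$ share four consecutive vertices $V_0,\dots,V_3$. Comparing angles, we see that $V_k$ and $\gamma\inv V_k$ lie over the same vertex of $\Theta$ for $k=1,2$. Hence $i=j$. If $i=0$, then as $\Theta_0$ is a simple graph, some $f\in F$ sends $(V_1,V_2)$ to $(\gamma\inv V_1,\gamma\inv V_2)$. So $\gamma f$ fixes two vertices and $\gamma\in F$. If $i\geq1$, then $g_i^{\epsilon}$ and $\gamma g_i^{\epsilon'}\gamma\inv$ both send $(V_0,V_1)$ to $(V_1,V_2)$ for suitable signs $\epsilon,\epsilon'$, so they are equal. Then $\gamma$ normalizes $\la g_i\ra$, and $\gamma T_i=\gamma\la g_i\ra\gamma\inv V_0=T_i$.

We have shown that \emph{distinct members of $\YY$ never share four consecutive vertices}. Moreover $Z\coloneqq T_0$ and the $Y_i\coloneqq T_i$ lie in distinct orbits, $\Gamma_Z=F$, and $\Gamma_{Y_i}$ normalizes $\la g_i\ra$.

\smallskip
\emph{Projections.} For $T\in\YY$ and $X\in\YY_0$, let $p_T(X)\neq\emptyset$ be the set of vertices of $T$ visible from $X$. Let $V\in p_T(X)$ and $V'\in p_T(X')$, and let $U$ be a vertex of the segment from $V$ to $V'$ at distance at least $2$ from both ends. Then $U\notin\{X,X'\}$ by visibility. Furthermore $d_U(V,V')>6\theta$, while $d_U(V,X)\leq2\theta$ and $d_U(V',X')\leq2\theta$. Therefore
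\begin{equation}\label{eq: middle}
U\in[X,X'].
\end{equation}
For $T'\neq T$, put $p_T(T')\coloneqq\bigcup_{X\in T'}p_T(X)$. We check the hypotheses of Theorem~\ref{thm: BBFS} with $\theta_0=22$.

If two vertices of $p_T(T')$ were at distance at least $7$, then by \eqref{eq: middle} and convexity $T'$ would contain four consecutive vertices of $T$. So $\diam p_T(T')\leq6$.

Now fix $X'\in T'$ and suppose that $d^p_T(T',T'')>22$. The sets $p_T(T')$ and $p_T(T'')$ are then at distance at least $11$. For any given $X''\in T''$, the tree $T$ has four consecutive vertices in the finite set $[X',X'']$, and these vertices determine $T$. This proves (A3).

Pick $V\in p_T(X')$. The segments from $V$ to the vertices of $p_T(T'')$ all pass through the same vertex $U$ at distance $2$ from $V$. By \eqref{eq: middle}, $U\in[X',X'']$ for every $X''\in T''$. Since $X''\notin[X',X'']$, Lemma~\ref{lem: intervals}(b) shows that $[X',U]\cup\{U\}$ is disjoint from $T''$. It then shows that $[X',X'']\cap T''=[U,X'']\cap T''$ for every $X''\in T''$. Thus $p_{T''}(X')=p_{T''}(U)$, and $d^p_{T''}(T',T)\leq12$.

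Theorem~\ref{thm: BBFS} now turns $\YY$ into a projection system with constant $242$. For $g\in\Gamma_T$, $V'\in p_T(T')$ and $V''\in p_T(T'')$, we have $d_T(T',gT'')\geq\mathrm{dist}_T(V',gV'')-44$. As $\Gamma_T$ acts freely on the oriented edges of the locally finite tree $T$, stabilizers act properly. Finally, a non-trivial element of $F$, or of $\la g_i^n\ra$ with $n\geq n_0$, moves every vertex of its tree by at least $n_0$, and $n_0-44>12\cdot242$.
\end{proof}

\section{Windmills and invariant random subgroups}\label{sec: windmills}

In this section a countable group $\Gamma$ acts on a projection system $\YY$ with constant $\theta$. Let $\ZZ$ be the set of pairs $(Y,H)$ where $H\leq\Gamma_Y$ is deep at $Y$. The group $\Gamma$ acts on it by $\gamma(Y,H)\coloneqq(\gamma Y,\gamma H\gamma\inv)$.

\begin{definition}
A \defin{windmill} is a set $W\subseteq\ZZ$ which is the graph of a map $Y\mapsto H_Y$ defined on a convex set $S=S(W)$, and which is invariant under the group $L=L(W)$ generated by the \defin{labels} $H_Y$. We put $H_Y\coloneqq\{1\}$ for $Y\notin S$. The windmill is \defin{tame} if
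\begin{equation}\label{eq: tame}
\forall X\in\YY,\ \forall g\in L\setminus H_X,\ \exists V\in S\setminus\{X,gX\},\quad d_V(X,gX)>4\theta.
\end{equation}
\end{definition}

In a tame windmill, the stabilizer of $X$ in $L$ is exactly $H_X$. Moreover, if $U\notin S$, then \emph{each $L$-orbit in $S$ contains at most one vertex visible from $U$}. Indeed, the vertex $V$ in \eqref{eq: tame} belongs to $[X,U]$ or to $[gX,U]$.

\subsection{Adding vertices}

A vertex $Y\notin S$ is \defin{addable} if $S\cup\{Y\}$ is convex. For $z=(Y,H)\in\ZZ$ with $Y$ addable, we put $W[z]\coloneqq\la L,H\ra\cdot(W\cup\{z\})$. This set is contained in every windmill which contains $W$ and $z$.

\begin{proposition}\label{prop: add}
If $W$ is tame, then $W[z]$ is a tame windmill, and its group is the free product $L*H$. A system of representatives of its orbits is obtained by adding $z$ to one for $W$.
\end{proposition}
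\begin{proof}
Put $T\coloneqq S\cup LY$. The group $L$ acts freely on $LY$. We claim that
\begin{equation}\label{eq: T}
[X,X']\subseteq S\quad\text{for all }X,X'\in T.
\end{equation}
By invariance and addability, it suffices to treat $[Y,gY]$ for $g\in L\setminus\{1\}$. By \eqref{eq: tame} this interval contains some $V\in S$, so it equals $[Y,V]\cup\{V\}\cup[V,gY]\subseteq S$. Thus $T$ is convex, and $d_Y(X,X')\leq2\theta$ for all $X,X'\in T\setminus\{Y\}$.

Let $\Lambda$ be the abstract free product $L*H$, acting on $\YY$ through $\Gamma$, and let $\TT$ be its Bass--Serre tree. Attach $gT$ to the black node $gL$, and $gY$ to the white node $gH$. Condition (T1) holds by freeness. Condition (T2) holds because for $h\in H\setminus\{1\}$ and $X,X'\in T\setminus\{Y\}$,
\[d_Y(X,hX')\geq d_Y(X,hX)-d_Y(hX,hX')>10\theta.\]
By Lemma~\ref{lem: tree}, $S'\coloneqq\Lambda T$ is convex. By item (c) of that lemma, the stabilizer of $Y$ in $\Lambda$ is $H$, we have $\Lambda Y\cap T=LY$, and an element of $\Lambda$ which sends a vertex of $S$ into $T$ belongs to $L$. It follows that $\Lambda$ embeds in $\Gamma$, that $W[z]$ is the graph of a map on $S'$, and that its orbits are as claimed. Also, the stabilizer in $\Lambda$ of a vertex of $S'$ is its label.

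It remains to prove \eqref{eq: tame} for a vertex $X$ and an element $g\in\Lambda$ outside its label. Suppose first that $X\in S'$, so that $gX\neq X$. If $X$ and $gX$ lie in a common translate of $T$, we may assume that it is $T$. Then $gX\in LX$ and the tameness of $W$ applies. Otherwise the chain from $X$ to $gX$ given by Lemma~\ref{lem: tree}(a) has an interior term, which we take as $V$.

Suppose now that $X\notin S'$. If $g$ fixes a node of $\TT$, we may assume that $g\in L$ or $g\in H$, and we use the tameness of $W$ or the deepness of $H$. Otherwise, the white nodes of the axis of $g$ carry a bi-infinite chain $(y_j)_{j\in\mathbb Z}$ with angles $>10\theta$, and $gy_j=y_{j+k}$ for some $k\geq1$. Assume for a contradiction that $d_{y_j}(X,gX)\leq4\theta$ for all $j$. Then $d_{y_j}(X,g^{\pm2}X)\leq8\theta$ for all $j$.

Put $\alpha_j\coloneqq d_{y_j}(y_{j-1},X)$. After replacing $g$ by $g\inv$ and reversing the chain if necessary, we have $\alpha_0>\theta$. Whenever $\alpha_j>\theta$, (A2) gives $d_{y_{j-1}}(X,\cdot)=d_{y_{j-1}}(y_j,\cdot)$, so that $\alpha_{j-1}>10\theta$. Translating by $g^2$, we get $\alpha_{j-1+2k}\geq\alpha_{j-1}-8\theta>\theta$. Hence $\alpha_j>\theta$ for all $j$, and $d_{y_j}(X,\cdot)=d_{y_j}(y_{j+1},\cdot)$ for all $j$. By Lemma~\ref{lem: chain}, $d_{y_j}(y_0,X)>10\theta$ for all $j\geq1$, which contradicts (A3).
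\end{proof}

We call a windmill \defin{finite} if it is obtained from the empty one by adding successively pairs $z_1,\dots,z_n$. It is then tame, and the $z_i$ represent its $n$ orbits. For $U\notin S$, let
\[B(W,U)\coloneqq\bigcup_{X\in S}[X,U]\setminus S.\]
The vertex $U$ is addable exactly when this set is empty.

\begin{lemma}\label{lem: progress}
Let $W$ be a finite windmill and let $U\notin S$ be a vertex which is not addable.
\begin{enumerate}[label=(\alph*)]
\item The set $B(W,U)$ is finite and contains an addable vertex.
\item Let $Y\in B(W,U)$ be addable, let $z=(Y,H)\in\ZZ$ and $X_0\in S$. Assume that
\begin{equation}\label{eq: nopull}
d_Y(hX_0,U)>4\theta\quad\text{for all }h\in H\setminus\{1\}.
\end{equation}
Then $U\notin S(W[z])$ and $B(W[z],U)\subseteq B(W,U)\setminus\{Y\}$.
\end{enumerate}
Condition \eqref{eq: nopull} is automatic when $Y\notin[X_0,U]$.
\end{lemma}
\begin{proof}
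The last assertion follows from the deepness of $H$.

(a) Only finitely many vertices of $S$ are visible from $U$. If $X\in S$ is not one of them, then $[X,U]\setminus S=[V,U]$ for a visible $V\in[X,U]$. So $B(W,U)$ is finite. By Lemma~\ref{lem: intervals}(a), $Y\in B(W,U)$ implies $B(W,Y)\subseteq B(W,U)\setminus\{Y\}$. Hence a vertex $Y\in B(W,U)$ for which $|B(W,Y)|$ is minimal is addable.

(b) We keep the notation of the previous proof. Let $X\in S$ be such that $Y\in[X,U]$. It suffices to find, for each $X'\in S'\setminus(S\cup\{Y\})$, some $V\in S\cup\{Y\}$ with $d_V(X',U)>2\theta$. Indeed this gives $X'\neq U$ and $[X',U]\subseteq S'\cup[V,U]$, and we know that $[Y,U]\subseteq[X,U]$.

Suppose that $X'=\ell Y$ with $\ell\in L\setminus\{1\}$. Choose $V\in S$ with $d_V(Y,\ell Y)>4\theta$. We have $V\notin[Y,U]$, since otherwise $Y\in[X,V]\subseteq S$ by Lemma~\ref{lem: intervals}(c). Hence $d_V(\ell Y,U)>2\theta$.

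Suppose that $X'\notin T$. Consider the geodesic of $\TT$ from the node $L$ to the nearest black node whose set contains $X'$, and let $\ell H$ be its first white node, $\ell\in L$. If $\ell\neq1$, take $V$ as above. There is a chain $V,\ell Y,\dots,X'$, so $d_V(X',U)=d_V(\ell Y,U)>2\theta$. If $\ell=1$, there is a chain $Y,X'',\dots,X'$ with $X''\in hT\setminus\{Y\}$ for some $h\in H\setminus\{1\}$ (possibly $X''=X'$). As $d_Y(X'',hX_0)\leq2\theta$, we get $d_Y(X',U)=d_Y(X'',U)>2\theta$, and we take $V\coloneqq Y$.
\end{proof}

\subsection{The invariant measure}

Fix an enumeration of $\YY$. A \defin{run} towards a finite list of vertices is the following procedure. Start from the empty windmill. As long as the list is not contained in $S(W)$, let $U$ be its first term outside $S(W)$. Let $Y$ be $U$ if $U$ is addable, and the first addable vertex of $B(W,U)$ otherwise. Choose a deep subgroup $H\leq\Gamma_Y$ and replace $W$ by $W[(Y,H)]$.

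\emph{Every run stops, whatever labels are chosen.} Indeed, fix the current target $U$ and some $X_0\in S(W)$. Each vertex of the finite set $[X_0,U]$ is added at most once. By Lemma~\ref{lem: progress}, every other step either adds $U$ or strictly decreases the finite set $B(W,U)$. We identify a run with the tuple $(z_1,\dots,z_n)$ of the pairs that it adds.

Let $A$ be the set of terms of the list, and let $W^*$ be any windmill with $A\subseteq S(W^*)$. By convexity there is a run which reads all its labels in $W^*$, and all its stages are contained in $W^*$. The same run is obtained from every windmill contained in $W^*$ whose domain contains $A$. So its last stage is the smallest such windmill. We denote it by $\hull_A(W^*)$; it depends neither on the order of the list nor on the enumeration of $\YY$. Consequently, for each choice of order and enumeration, \emph{taking the last stage is a bijection from the set of runs onto the set of windmills $W$ such that $A\subseteq S(W)$ and $\hull_A(W)=W$.}

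We view windmills as points of the compact space $(\Sub(\Gamma)\sqcup\{*\})^{\YY}$. All the sets and maps that we consider are Borel, as their definitions only involve countable quantifiers.

Suppose now given probability measures $\nu_Y$ on the deep subgroups of $\Gamma_Y$ such that $\gamma_*\nu_Y=\nu_{\gamma Y}$. Then $m\coloneqq\sum_Y\delta_Y\otimes\nu_Y$ is a $\Gamma$-invariant $\sigma$-finite measure on $\ZZ$. Endow $\bigsqcup_n\ZZ^n$ with the measure $m^*\coloneqq\sum_nm^{\otimes n}$. In a \defin{random run}, each new label is drawn from $\nu_Y$, independently of the past. The next vertex and the decision to stop are functions of the past, so the law of a random run is the restriction of $m^*$ to the set of runs.

\begin{lemma}\label{lem: reps}
Let $E\subseteq\bigsqcup_n\ZZ^n$ be Borel and let $\psi\colon E\to\bigsqcup_n\ZZ^n$ be an injective Borel map. Assume that for each $\mathbf z\in E$, the tuples $\mathbf z$ and $\psi(\mathbf z)$ are two systems of representatives of the orbits of one windmill. Then $\psi$ preserves $m^*$.
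\end{lemma}
\begin{proof}
The tuple $\psi(\mathbf z)$ is obtained from $\mathbf z\in\ZZ^n$ by permuting the coordinates and moving each of them by an element of $\Gamma$. So $\psi$ is piecewise given by elements of the countable groups $\Gamma^n\rtimes\Sym(n)$, and these preserve $m^{\otimes n}$.
\end{proof}

Let $\Omega$ be the set of windmills $\omega$ with $S(\omega)=\YY$. We write $L_\omega$ for $L(\omega)$. By definition $L_\omega$ fixes the point $\omega\in\Omega$.

\begin{theorem}\label{thm: measure}
There is a $\Gamma$-invariant probability measure $\mu$ on $\Omega$ such that, for every finite list with set of terms $A$, the windmill $\hull_A(\omega)$ is distributed as the last stage of a random run towards this list. In particular $H_Y(\omega)$ has law $\nu_Y$.

Moreover, for every $\omega\in\Omega$ we have $L_\omega\cap\Gamma_Y=H_Y(\omega)$ for all $Y$, and $L_\omega$ is a free product of labels of $\omega$.
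\end{theorem}
\begin{proof}
Consider two orderings of $A$ and two enumerations of $\YY$. Matching the runs which have the same last stage gives a bijection to which Lemma~\ref{lem: reps} applies. So the law $\mu_A$ of the last stage of a random run depends only on $A$. This has two consequences. First, $\gamma_*\mu_A=\mu_{\gamma A}$. Second, if $A\subseteq A'$, then $\hull_A$ sends $\mu_{A'}$ to $\mu_A$, as one sees by listing the elements of $A$ first.

Now perform an infinite random run which aims successively at all the vertices of $\YY$. The union of its stages is a point $\omega\in\Omega$, and we let $\mu$ be its law. By the second consequence, $\hull_A(\omega)$ has law $\mu_A$ for every finite $A$. These hulls determine the finite-dimensional marginals of $\mu$, so $\mu$ is invariant by the first consequence.

Finally, every $\omega\in\Omega$ is the union of the stages of the infinite run which reads its labels in $\omega$. The last assertions thus follow from Proposition~\ref{prop: add}.
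\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\hat d$ be the relative metric on $F$. It is left-invariant, may take the value $\infty$, and has finite balls. By \cite[Sect.~5.1]{BBFS}, $\Gamma/F$ is a projection system in which $d_F(X,X')$ is the $\hat d$-diameter of $p(X)\cup p(X')$, for some $F$-equivariant family of non-empty sets $p(X)\subseteq F$. Put $\Phi\coloneqq\{f\neq1\colon\hat d(1,f)\leq12\theta\}$.

If the IRS $H$ almost surely avoids $\Phi$, then so do all its conjugates in $F$. For $h\in H\setminus\{1\}$ and $x\in p(X)$ we get $d_F(X,hX)\geq\hat d(1,x\inv hx)>12\theta$, so $H$ is almost surely deep. We let $\nu_{\gamma F}$ be the law of $\gamma H\gamma\inv$, apply Theorem~\ref{thm: measure} and take $L\coloneqq L_\omega$.
\end{proof}

\subsection{Separation, faithfulness and ergodicity}\label{sec: properties}

In this subsection we fix a vertex $Z$, put $F\coloneqq\Gamma_Z$ and $\nu\coloneqq\nu_Z$, and assume the following.
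\begin{enumerate}[label=(H\arabic*)]
\item Stabilizers act properly, $F$ is torsion-free and $F\neq\Gamma$.
\item The trivial subgroup belongs to the support of every $\nu_Y$.
\item The measure $\nu$ is atomless and $F$-ergodic, and $\nu$-almost every subgroup has infinite index in $F$ and is its own normalizer in $F$.
\end{enumerate}
Let $\pi\colon(\Omega,\mu)\to(\Sub(F),\nu)$ be the $F$-equivariant map $\omega\mapsto H_Z(\omega)$. Since $\nu$ is atomless and $\Gamma$ is countable, Fubini's theorem shows that in a random run whose first vertex lies in $\Gamma Z$, almost surely
\begin{equation}\label{eq: fresh}
z_i\notin\Gamma z_1\quad\text{for all }i>1.
\end{equation}

\begin{lemma}\label{lem: separation}
For almost every $\omega$, we have $L_\omega=\{\gamma\in\Gamma\colon\pi(\gamma\omega)=\pi(\omega)\}$. In particular $L_\omega$ is the stabilizer of $\omega$, and $\pi$ is injective on almost every $\Gamma$-orbit.
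\end{lemma}
\begin{proof}
Fix $\gamma$, and consider the run towards $(Z,\gamma\inv Z)$ read in $\omega$. The element of $\omega$ above $\gamma\inv Z$ is $\ell z_i$ for some $i$ and some $\ell\in L_\omega$. The equality $\pi(\gamma\omega)=\pi(\omega)$ means that $\gamma\ell z_i=z_1$. By \eqref{eq: fresh} this almost surely forces $i=1$. Then $\gamma\ell$ belongs to $F$ and normalizes $\pi(\omega)$, so $\gamma\ell\in\pi(\omega)\leq L_\omega$ and $\gamma\in L_\omega$. The converse holds because $L_\omega$ fixes $\omega$.
\end{proof}

\begin{lemma}\label{lem: faithful}
Every $\gamma\neq1$ moves a set of positive measure in $\Omega$.
\end{lemma}
\begin{proof}
By (H1), $\gamma$ cannot fix both $Z$ and another vertex of $\Gamma Z$. So $\gamma X\neq X$ for some $X\in\Gamma Z$. Consider a random run towards $(X,\gamma X)$, and put $X_0\coloneqq X$ and $U\coloneqq\gamma X$. When an intermediate vertex $Y$ is added, condition \eqref{eq: nopull} only asks its label to avoid a finite subset of $\Gamma_Y\setminus\{1\}$. By (H2) this has positive conditional probability. As long as the condition holds, there are at most $|[X,U]|$ intermediate steps, by Lemma~\ref{lem: progress}(b). So with positive probability it holds at all of them, and then $\gamma X$ is the vertex of some $z_i$ with $i>1$. By \eqref{eq: fresh} we have $z_i\neq\gamma z_1$, whence $\gamma\omega\neq\omega$.
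\end{proof}

\begin{lemma}\label{lem: ergodic}
The action of $F$ on $(\Omega,\mu)$ is ergodic.
\end{lemma}
\begin{proof}
Let $A\subseteq\YY$ be a finite set containing $Z$ and let $f\in F$. We use runs towards $A$ and $fA$ which start at $Z$. Let $\rho_f$ be the law of $(\hull_A(\omega),\hull_{fA}(\omega))$. Let $\rho'_f$ be the law of the pair $(W,W')$ obtained by drawing a common first label $H$ from $\nu$ and then completing the two runs independently. Say that such a pair is \defin{far} if $d_Z(X,X')>10\theta$ for all $X\in S(W)\setminus\{Z\}$ and $X'\in S(W')\setminus\{Z\}$.

\smallskip
(a) \emph{We claim that $\rho_f\geq\rho'_f$ on the set of far pairs.}

Let $(W,W')$ be far, with groups $L,L'$ and runs $(z_1,\dots,z_n)$ and $(z_1,z'_2,\dots,z'_{n'})$. Let $\Lambda\coloneqq L*_HL'$, and subdivide each edge of its Bass--Serre tree by a white node. Attach $gS(W)$ to $gL$, attach $gS(W')$ to $gL'$, and attach $gZ$ to $gH$. Condition (T1) holds since $H$ is the stabilizer of $Z$ in both $L$ and $L'$, and (T2) holds since the pair is far. By Lemma~\ref{lem: tree}(b) and (c), $W''\coloneqq\Lambda(W\cup W')$ is a windmill, and its orbits are represented by $(z_1,\dots,z_n,z'_2,\dots,z'_{n'})$.

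The hulls of $A$, $fA$ and $A\cup fA$ in $W''$ are $W$, $W'$ and $W''$ respectively. Hence $W''$ determines the pair, and it is the last stage of a run towards $A\cup fA$. The measure $\rho'_f$ is the image of the restriction of $m^*$ to the above tuples. By Lemma~\ref{lem: reps}, the $\rho'_f$-measure of a Borel set of far pairs equals the $\mu_{A\cup fA}$-measure of the corresponding set of windmills $W''$. This proves the claim.

\smallskip
(b) \emph{Let $W$ be a finite windmill with $z_1=(Z,H)$. We claim that there is a finite set $D\subseteq\YY\setminus\{Z\}$ such that each function $d_Z(X,\cdot)$, $X\in S(W)\setminus\{Z\}$, equals $d_Z(hX',\cdot)$ for some $h\in H$ and $X'\in D$.}

We argue by induction, with the notation of Proposition~\ref{prop: add}. If $X\in S'\setminus T$, there is a chain $Z,\ell Y,\dots,X$ with $\ell\in L$, so $d_Z(X,\cdot)=d_Z(\ell Y,\cdot)$. If $[Z,\ell Y]$ contains a vertex $V$, then $V\in S$ by \eqref{eq: T}, and $d_Z(\ell Y,\cdot)=d_Z(V,\cdot)$. If $[Z,\ell Y]$ is empty, then $\ell\inv Z$ is visible from $Y$, and this happens for at most one coset $H\ell$. So at most one vertex has to be added to $D$.

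\smallskip
(c) \emph{We claim that $\rho_f$ and $\rho'_f$ are arbitrarily close in total variation for suitable $f\in F$.}

Let $\epsilon>0$. Choose a finite set $D$ which works in (b) for a set of windmills of $\mu_A$-measure $>1-\epsilon$. By properness, the set $\Psi$ of all $g\in F$ such that $d_Z(X,gX')\leq10\theta$ for some $X,X'\in D$ is finite. Under $\rho'_f$, both $W$ and $f\inv W'$ have law $\mu_A$. If $D$ works for both of them and the pair is not far, then $hf\in\Psi$ for some $h\in H$. So the pair fails to be far with probability at most
\[2\epsilon+\nu(\{H\colon f\in H\Psi\}).\]
Take for $f$ the $k$th position of a symmetric random walk on $F$ whose step distribution has full support. When $H$ has infinite index, the probability that $f$ lies in a given coset $Hg$ tends to $0$ as $k\to\infty$. So the last term is less than $\epsilon$ for some $f$, and the claim follows from (a).

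\smallskip
Now let $J\subseteq\Omega$ be $F$-invariant and let $\epsilon>0$. Choose an event $E$ with $\mu(J\triangle E)<\epsilon$ which depends only on the labels of a finite set $A\ni Z$. By (c), for some $f\in F$ the number $\mu(E\cap fE)$ is within $\epsilon$ of $\int\mu(E\mid\pi)\,\mu(fE\mid\pi)\,d\mu$. As $fJ=J$, it follows that $\mu(J)$ is within $5\epsilon$ of $\int\mu(J\mid\pi)^2\,d\mu$. So these two numbers are equal, which means that $J$ is $\pi$-measurable. We conclude by the ergodicity of $\nu$.
\end{proof}

\section{Full groups and density}\label{sec: density}

Null sets are neglected in this section. We use three standard facts. Every p.m.p.\ equivalence relation is generated by countably many involutions \cite[Thm.~1.3]{KM}. If its classes are infinite, then every Borel set is the support of an involution of the full group \cite[Prop.~7.4]{KM}. The third fact is due to Kittrell and Tsankov.

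\begin{theorem}[{\cite[Thm.~4.7]{KT}}]\label{thm: KT}
If a p.m.p.\ equivalence relation $\RR$ is generated by countably many subrelations $\RR_i$, then the groups $[\RR_i]$ generate a dense subgroup of $[\RR]$.
\end{theorem}

Given a p.m.p.\ action of $\Gamma$ and a subgroup $\Lambda\leq\Gamma$, we write $\RR_\Lambda$ for the orbit relation of $\Lambda$.

\begin{proposition}\label{prop: density}
Let $\Gamma\acts(\Omega,\mu)$ be a p.m.p.\ action and let $F\leq\Gamma$. Let $\pi\colon(\Omega,\mu)\to(\Omega_0,\nu)$ be an $F$-equivariant factor map onto a dense action of $F$. Assume that $\pi$ is injective on almost every $\Gamma$-orbit, and that the maps $\omega\mapsto\pi(\gamma\omega)$, $\gamma\in\Gamma$, generate the $\sigma$-algebra of $\Omega$. Then the closure $G$ of the image of $\Gamma$ in $[\RR_\Gamma]$ contains $[\RR_N]$, where $N$ is the normal closure of $F$.
\end{proposition}

We first isolate a fact about permutations. Consider the free product $P\coloneqq\Alt(5)*\la s\mid s^2\ra$. For $0\leq k\leq5$, let $\phi_k\colon P\to\Sym(6)$ be the homomorphism which is the inclusion on $\Alt(5)$, with $\phi_0(s)=1$ and $\phi_k(s)=(k\ 6)$ for $k\geq1$. Let $\phi_\infty\colon P\to\la s\ra$ be the retraction which kills $\Alt(5)$.

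\begin{lemma}\label{lem: word}
For each $\sigma\in\Alt(5)$ there is $w\in P$ such that $\phi_1(w)=\sigma$ and $\phi_k(w)=1$ for $k\in\{0,2,3,4,5,\infty\}$.
\end{lemma}
\begin{proof}
Let $K$ be the intersection of these six kernels. It contains the commutator of $[(1\,2\,3),s]$ and $[(1\,4\,5),s]$. The images of these two elements under $\phi_1$ are $3$-cycles with supports $\{1,2,6\}$ and $\{1,4,6\}$, which do not commute. As $\phi_1$ is onto, $\phi_1(K)$ is a non-trivial normal subgroup of $\Sym(6)$, so it contains $\Alt(6)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: density}]
Let $\Srel$ be the orbit relation of $F$ on $\Omega_0$. The map $\pi$ is a bijection from each $F$-orbit onto its image, so every element of $[\Srel]$ lifts uniquely to $[\RR_F]$. Lifting is an isometric homomorphism which is compatible with the actions of $F$. Hence \emph{$G$ contains the lifts of all the elements of $[\Srel]$}. Let $\mathcal B$ be the $\sigma$-algebra of $\pi$-measurable sets. For every $\gamma\in\Gamma$, each member of $\gamma\mathcal B$ is then the support of an involution in $G$. We fix a totally bounded separable metric which induces the Borel structure of $\Omega_0$.

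Let $A\in\mathcal B$ and $f_1=1,f_2,\dots,f_5\in F$ be such that the sets $f_kA$ are pairwise disjoint. For a Borel set $C\subseteq A$ and $\sigma\in\Alt(5)$, let $\sigma_C$ be the transformation which sends $f_k\omega$ to $f_{\sigma(k)}\omega$ for $\omega\in C$, and fixes all the other points. Let $\mathcal C$ be the collection of those $C\subseteq A$ such that $\sigma_C\in G$ for all $\sigma$. It contains the subsets of $A$ which belong to $\mathcal B$, and it is closed under complements in $A$ and limits in measure. It is also closed under intersections, because $[\sigma_C,\sigma'_{C'}]=[\sigma,\sigma']_{C\cap C'}$ and $\Alt(5)$ is perfect. So $\mathcal C$ is a $\sigma$-algebra on $A$.

\smallskip
(a) \emph{We claim that $A\cap B\in\mathcal C$ for all $\gamma\in\Gamma$ and $B\in\gamma\mathcal B$.}

Fix $\sigma\in\Alt(5)$ and take $w$ from Lemma~\ref{lem: word}. Consider finite partitions $A=\bigsqcup_iA_i$ in $\mathcal B$ and $B=\bigsqcup_jB_j$ in $\gamma\mathcal B$, and involutions $s_j\in G$ with support $B_j$. Let $w_{ij}\in G$ be the image of $w$ under the homomorphism which sends $\tau\in\Alt(5)$ to $\tau_{A_i}$ and $s$ to $s_j$.

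Say that $\omega\in A_i$ is \emph{$j$-regular} if either none of the points $f_k\omega$ lies in $B_j$, or exactly one does and its image under $s_j$ lies outside $\bigcup_lf_lA_i$. In that case $P$ acts on the orbit of $\omega$ through $\phi_0$ or $\phi_k$ respectively, so $w_{ij}$ agrees with $\sigma_{A_i\cap B_j}$ on this orbit. On the orbits which miss $\bigcup_lf_lA_i$, the group $P$ acts through $\phi_\infty$, and both transformations are trivial. They can therefore differ only at the points $f_k\omega$ and $s_jf_k\omega$, where $\omega\in A_i$ is not $j$-regular.

Let $I$ be the set of $\omega\in A$ which are not $j$-regular for some $j$. For a given $\omega$ there are at most five such $j$. Since $d_u$ is bi-invariant,
\[d_u\Big(\prod_{i,j}w_{ij},\ \sigma_{A\cap B}\Big)\leq\sum_{i,j}d_u(w_{ij},\sigma_{A_i\cap B_j})\leq50\,\mu(I).\]
If $\omega\in I$, then one of the following occurs.
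\begin{enumerate}[label=(\roman*)]
\item Two of the points $f_k\omega$ lie in the same $B_j$.
\item Case (i) fails, and for some $j,k,l$ we have $f_k\omega\in B_j$ and $\omega'\coloneqq f_l\inv s_jf_k\omega$ lies in the same $A_i$ as $\omega$.
\end{enumerate}
In case (ii) we have $\omega'\neq\omega$, for otherwise $f_k\omega$ and $f_l\omega$ would be two distinct points of $B_j$.

The points $\pi(\gamma\inv f_k\omega)$, $1\leq k\leq5$, are almost surely distinct. So (i) has arbitrarily small measure when the sets $\pi(\gamma\inv B_j)$ have small enough diameters. Fix such a partition of $B$ and the involutions $s_j$. There are now finitely many candidates for $\omega'$, and those which differ from $\omega$ satisfy $\pi(\omega')\neq\pi(\omega)$. So (ii) has arbitrarily small measure when the sets $\pi(A_i)$ have small enough diameters. As $G$ is closed, $\sigma_{A\cap B}\in G$.

The $\sigma$-algebras $\gamma\mathcal B$ generate that of $\Omega$, so \emph{$\mathcal C$ contains all the Borel subsets of $A$}.

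\smallskip
(b) \emph{We claim that $G$ contains every involution of $[\RR_F]$.}

Let first $c\in[\RR_F]$ have order $3$, and let $C$ be a fundamental domain for $c$ on its support. The $F$-orbits are infinite. So for $\omega\in C$ there are $f_1=1,f_2,\dots,f_5\in F$ such that the points $f_k\omega$ are distinct, $f_2\omega=c\omega$ and $f_3\omega=c^2\omega$. The points $f_k\pi(\omega)$ are distinct as well. Hence $\omega$ belongs to a set $A$, taken from a fixed countable subalgebra which generates $\mathcal B$ and is $F$-invariant, such that the $f_kA$ are pairwise disjoint. There are countably many possibilities for these data. Thus $c$ is a convergent product of disjointly supported transformations of the form $(1\,2\,3)_{C'}$, and $c\in G$ by (a).

Now let $t\in[\RR_F]$ be an involution, let $C$ be a fundamental domain for $t$ on its support, and let $t'\in[\RR_F]$ be an involution with support $C$. On each set $\{\omega,t\omega,t'\omega,tt'\omega\}$ with $\omega\in C$, the map $t$ is a double transposition, hence a product of two $3$-cycles. So $t$ is a product of two elements of order $3$ of $[\RR_F]$.

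\smallskip
The full group of the relation generated by one involution consists of involutions. By (b) and Theorem~\ref{thm: KT}, $G$ contains $[\RR_F]$. It then contains $[\RR_{\gamma F\gamma\inv}]$ for all $\gamma\in\Gamma$, and a second application of Theorem~\ref{thm: KT} gives $G\geq[\RR_N]$.
\end{proof}

\section{Proof of the main theorem}

Let $\Gamma$, $r$ and $\Srel$ be as in Theorem~A. For the first assertion alone, one can take $r=2$ and $\Srel$ hyperfinite.

\begin{step}[choosing the labels]
Let $\YY$, $Z$, $Y_i$, $g_i$ and $n_0$ be given by Proposition~\ref{prop: geometry}, and put $F\coloneqq\Gamma_Z\simeq\FF_r$. By the main theorem of \cite{CGL}, $\Srel$ is the orbit relation of a dense totipotent action of $F$. Let $\nu_Z$ be its IRS. The stabilizer map of a dense action is essentially injective \cite[Prop.~2.4]{LM18}, so this action is isomorphic to $F\acts(\Sub(F),\nu_Z)$. In particular $\nu_Z$ is atomless and ergodic, and almost every subgroup is its own normalizer. By totipotency, almost every subgroup has infinite index, and the support of $\nu_Z$ contains $\{1\}$. All the subgroups of $F$ are deep at $Z$.

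Let $\nu_{Y_i}$ be the uniform measure on the three subgroups
\[\{1\},\qquad\la g_i^{n_0}\ra,\qquad\la g_i^{n_0+1}\ra,\]
which are deep and normal in $\Gamma_{Y_i}$. These measures extend uniquely to an equivariant family $(\nu_Y)_{Y\in\YY}$. Finally $F\neq\Gamma$, since $g_1$ has infinite order and so cannot fix both $Y_1$ and $Z$. Hence (H1), (H2) and (H3) hold.
\end{step}

\begin{step}[defining the action]
Let $\Gamma\acts(\Omega,\mu)$ be the p.m.p.\ action given by Theorem~\ref{thm: measure}, and put $\RR\coloneqq\RR_\Gamma$. The space is atomless because it factors onto $(\Sub(F),\nu_Z)$. The action is ergodic by Lemma~\ref{lem: ergodic}, and $\Gamma\to[\RR]$ is injective by Lemma~\ref{lem: faithful}.

By Lemma~\ref{lem: separation}, the stabilizer of almost every $\omega$ is $L_\omega$. This group is a free product of free groups, hence is free. Its intersection with $F$ is $\pi(\omega)$, which is also the stabilizer of the point $\pi(\omega)$ in $F$. So $\pi$ is the factor map required in the second assertion of the theorem.
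\end{step}

\begin{step}[the orbits]
Let $N$ be the normal closure of $F$ in $\Gamma$. We claim that $\RR_N=\RR$.

Consider the subgroup $M_\omega\coloneqq NL_\omega$. For $f\in F$ we have $M_{f\omega}=fM_\omega f\inv=M_\omega$. By Lemma~\ref{lem: ergodic}, $M_\omega$ is almost surely equal to a fixed subgroup $M$. Each of $g_i^{n_0}$ and $g_i^{n_0+1}$ belongs to $L_\omega$ with probability at least $1/3$. So $M$ contains both, and $g_i\in M$. As the $g_i$ generate $\Gamma$, we get $M=\Gamma$. Therefore $\Gamma\omega=NL_\omega\omega=N\omega$ for almost every $\omega$.
\end{step}

\begin{step}[density]
By Lemma~\ref{lem: separation}, $\pi$ is injective on almost every $\Gamma$-orbit, and the family $(\pi(\gamma\omega))_{\gamma\in\Gamma}$ almost surely determines $L_\omega$. This group determines $\omega$, since $H_Y(\omega)=L_\omega\cap\Gamma_Y$. So the maps $\omega\mapsto\pi(\gamma\omega)$ generate the $\sigma$-algebra of $\Omega$ up to null sets. Proposition~\ref{prop: density} now shows that the closure of $\Gamma$ contains $[\RR_N]$, which is $[\RR]$ by the previous step. This finishes the proof of Theorem~A.\qed
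\end{step}

\begin{remark}\label{rem: many}
The group $[\Srel]$ embeds in $[\RR]$ by lifting, and hence in the unitary group of the $\mathrm{II}_1$ factor of $\RR$. Taking for $\Srel$ the orbit relation of a Bernoulli shift, we can thus make this unitary group contain any prescribed infinite finitely generated group. Ozawa \cite[Thm.~2]{Oza} exhibited an uncountable family of finitely generated groups, of which the unitary group of a separable $\mathrm{II}_1$ factor can contain only countably many. Consequently, \emph{every group as in Theorem A is dense in the full groups of uncountably many ergodic p.m.p.\ equivalence relations whose von Neumann algebras are pairwise non-isomorphic.}
\end{remark}

\end{document}
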